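\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\begin{document}

\title{On the width of commutator subgroups in compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\emph{Abstract}
\end{center}

\noindent Let $H$ be a closed normal subgroup of a compact Hausdorff group $G$, and suppose that the maximal profinite quotient of $G/\mathrm{C}_G(H)$ is topologically generated by $d$ elements. We prove that every element of the abstract subgroup $[H,G]$ is a product of $d+1$ commutators $[h,g]$. For each $d\geq2$ this is best possible, even when $G$ is a finite $d$-generator group and $H=G$.

\setcounter{section}{-1}

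\section{Introduction}

Let $G$ be a compact Hausdorff group, $G^0$ its identity component and $H$ a closed normal subgroup. Nikolov and Segal (\cite{NS3}, Theorems 1.1 and 1.2) proved that if $G/G^0$ is topologically generated by $d$ elements then $[H,G]$ is closed. They did so by bounding, in terms of $d$, the number of commutators needed to express an element of $[H,G]$. Here we weaken the hypothesis and find the exact bound.

\begin{theorem}
\label{upper}Let $H$ be a closed normal subgroup of a compact Hausdorff group $G$, and suppose that $G/G^0\mathrm{C}_G(H)$ can be generated topologically by $d$ elements. Then every element of $[H,G]$ is a product of $d+1$ commutators $[h,g]$ with $h\in H$, $g\in G$; if $d=1$, a single commutator suffices. In particular $[H,G]$ is closed.
\end{theorem}

\begin{theorem}
\label{lower}For each $d\geq2$ there is a finite $d$-generator group $G$ such that some element of $G'$ is not a product of $d$ commutators.
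\end{theorem}

Thus Theorem \ref{upper} is optimal for every $d$. For $d\geq2$, the largest commutator width of a finite $d$-generator group is exactly $d+1$, and so is the commutator width of the free profinite group of rank $d$.

The bound obtained in \cite{NS3} grows at least as fast as $d^3$. For finite groups the best earlier bounds known to us are also cubic: see \cite{NS1}, Theorem 1.7, which gives $12d^3+O(d^2)$, and \cite{NS2}, Theorem 3.1. A quadratic bound for the derived group of a finite soluble group is due to Segal \cite{Se}. A result for finite groups with generators taken modulo $\mathrm{C}_G(H)$ was announced in \cite{NS2}, Subsection 1.1.2, and a special case is Theorem 1.3 of \cite{NS3}. The theorems of \cite{NS2} and \cite{NS3} on finite groups allow the second entries of the commutators to be prescribed in advance. We do not improve those statements, nor do we address the results of \cite{NS3} on dense normal subgroups.

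The overall strategy is taken from \cite{Se} and \cite{NS1}: one lifts a solution down a normal series, making sure at each step that certain elements continue to generate the group. We let \emph{both} entries of each commutator vary, and ask only that all the entries together generate. The lifts can then be counted by a character formula of Frobenius type, and the count is precise enough to give both theorems. The upper bound relies on the classification of finite simple groups, but only in Subsection \ref{nonab} and the lemmas quoted there.

\medskip
\noindent\textbf{Notation.} We write $[x,y]=x^{-1}x^y$, and $\mathrm{Z}_2(G)$ for the second centre of $G$. Simple groups are non-abelian. For $\mathbf{x}=(a_1,b_1,\ldots,a_c,b_c)\in G^{(2c)}$ put
\[
w(\mathbf{x})=[a_1,b_1]\cdots[a_c,b_c],
\]
and let $\langle\mathbf{x}\rangle$ be the subgroup generated by the entries of $\mathbf{x}$. If $N\vartriangleleft G$, an $N$\emph{-lift} of $\mathbf{x}$ is a tuple $\mathbf{x}\cdot\mathbf{u}$ (entrywise product) with $\mathbf{u}\in N^{(2c)}$. A \emph{random} lift is obtained by choosing $\mathbf{u}$ according to Haar measure; $\mathbb{P}$ and $\mathbb{E}$ denote probability and expectation.

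\section{The upper bound}

\subsection{The main result}

We begin by deducing Theorem \ref{upper} from an essentially finite statement, Proposition \ref{key}. Put $c=d+1$ if $d\neq1$, and $c=1$ if $d=1$. Let $\mathcal{Y}$ be the set of all products of $c$ commutators $[h,g]$ with $h\in H$ and $g\in G$. This set is compact, and the claim is that it contains $[H,G]$.

\medskip
\emph{First reduction.}
\medskip

As in \cite{NS3}, we may suppose that $G$ is a Lie group. Indeed, the closed normal subgroups $N$ with $G/N$ a Lie group form a filter base with trivial intersection (\cite{HM}, Lemma 9.1), so $\mathcal{Y}=\bigcap_N\mathcal{Y}N$; and the hypothesis passes to each pair $G/N$, $HN/N$.

\medskip
\emph{Second reduction.}
\medskip

The following lemma is proved in Subsection \ref{lemmas}.

\begin{lemma}
\label{goto}Let $P$ be a closed connected semisimple normal subgroup of a compact Lie group $G$, and let $a,b\in G$. Then every element of $[a,b]P$ has the form $[au,bv]$ with $u,v\in P$.
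\end{lemma}

Taking $P=(H^0)'$, we see that $\mathcal{Y}P=\mathcal{Y}$. So we may factor out $P$ and suppose that $U=H^0$ is a torus.

\medskip
\emph{Conclusion of the proof.}
\medskip

Put $C=G^0\mathrm{C}_G(H)$, so that $G=C\langle g_1,\ldots,g_d\rangle$ for suitable $g_i$. The open normal subgroup $C$ centralizes $U$, and $U_1=[U,G]=\prod_i[U,g_i]$ is a subtorus. Since $G$ acts on the Lie algebra of $U$ through a finite group, Maschke's theorem shows that $U_1$ has no non-trivial $G$-invariant character.

Work for the moment modulo $U_1$, so that $U$ is central. Let $h\in H$ and $n=|H:U|$. The map $y\mapsto[h,y]$ is a continuous homomorphism $G^0\to U$, and $[h,y]^n=[h^n,y]=1$. Its image is finite and connected, hence trivial. Thus $[H,C]=1$. As $H/U$ and $G/C$ are finite, a theorem of Baer (\cite{R}, 14.5.2) now shows that $[H,G]$ is finite. We may therefore apply to $G/U_1$ the following result.

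\begin{proposition}
\label{key}Let $H$ and $C$ be normal subgroups of a group $G$ such that $[H,C]=1$ and $K=[H,G]$ is finite. Suppose that $G=C\langle g_1,\ldots,g_d\rangle$, and put $g_{d+1}=1$. Then for each $k\in K$ there exists $\mathbf{x}=(a_1,b_1,\ldots,a_{d+1},b_{d+1})$ with $a_i\in H$ and $b_i\in g_iK$ such that
\[
w(\mathbf{x})=k\qquad\text{and}\qquad G=C\langle\mathbf{x}\rangle.
\]
\end{proposition}

Return to the Lie group $G$, and let $k\in[H,G]$. We obtain $\mathbf{x}\in G^{(2c)}$ with all $a_i\in H$, $w(\mathbf{x})\in kU_1$ and $G=C\langle\mathbf{x}\rangle$. (If $d=1$ the proposition is not needed: modulo $U_1$ the group $H$ is central-by-cyclic, hence abelian, and we can take $\mathbf{x}=(h,g_1)$ for some $h\in H$.) No non-trivial character of $U_1$ is invariant under $\langle\mathbf{x}\rangle$. So by Lemma \ref{fourier}(iii) below, some $U_1$-lift $\mathbf{y}$ of $\mathbf{x}$ has $w(\mathbf{y})=k$. Thus $k\in\mathcal{Y}$, and Theorem \ref{upper} follows.

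\subsection{Counting lifts}

The next lemma is a relative form of the Frobenius--Mednykh formula. For homomorphisms from closed surface groups, the corresponding formula was given by Turaev \cite{T}.

\begin{lemma}
\label{fourier}Let $N\vartriangleleft G$, where either $N$ is finite or $N$ is a torus in the compact Lie group $G$. Let $\mathbf{y}$ be a random $N$-lift of $\mathbf{x}\in G^{(2c)}$, where $c\geq1$, and put $\nu=w(\mathbf{x})^{-1}w(\mathbf{y})\in N$. Let $\rho$ be an irreducible unitary representation of $N$, with character $\chi$.

\emph{(i)} If $\chi$ is $\langle\mathbf{x}\rangle$-invariant then $\mathbb{E}\rho(\nu)$ is $\chi(1)^{-2c}$ times a unitary matrix. Otherwise $\mathbb{E}\rho(\nu)=0$.

\emph{(ii)} If $\rho$ extends to $G$ then $\mathbb{E}\rho(w(\mathbf{y}))=\chi(1)^{-2c}I$.

\emph{(iii)} If $N$ is a torus with no non-trivial $\langle\mathbf{x}\rangle$-invariant character, then $\nu$ takes every value in $N$.
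\end{lemma}

\begin{proof}
Write ${}^g\rho(y)=\rho(y^g)$. Let $\rho_1,\rho_2$ be irreducible unitary representations of $N$ of degree $m$, let $X$ be a matrix and $u$ a random element of $N$. If $\rho_2=\Theta^{-1}\rho_1\Theta$ with $\Theta$ unitary, the Schur relations give
\begin{align*}
\mathbb{E}\,\rho_1(u)^{-1}X\rho_2(u)&=m^{-1}\mathrm{tr}(X\Theta^{-1})\Theta,\\
\mathbb{E}\,\mathrm{tr}(\rho_1(u)^{-1}X)\rho_2(u)&=m^{-1}\Theta^{-1}X\Theta.
\end{align*}
Both averages vanish if $\rho_1$ and $\rho_2$ are inequivalent.

Suppose first that $c=1$, with $\mathbf{x}=(a,b)$ and $\mathbf{y}=(au,bv)$. Then
\begin{equation}
\nu=(u^{-1})^{[a,b]}\,(v^{-1})^{a^b}\,u^b\,v. \label{nu}
\end{equation}
Average $\rho(\nu)$ over $u$ by the first relation, and then over $v$ by the second. The result is $\chi(1)^{-2}$ times a unitary matrix if ${}^{[a,b]}\chi={}^b\chi$ and ${}^{a^b}\chi=\chi$, and is zero otherwise. These two conditions say that $\chi$ is fixed by $(ab)^{-1}a^b$ and $a^b$, which generate $\langle a,b\rangle$.

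In general $\nu=\nu_1^{h_1}\cdots\nu_c^{h_c}$, where the $\nu_i$ are independent variables of the form (\ref{nu}) and $h_i=\prod_{j>i}[a_j,b_j]$. So $\mathbb{E}\rho(\nu)=\prod_i\mathbb{E}\,{}^{h_i}\rho(\nu_i)$, and (i) follows on considering $i=c,c-1,\ldots,1$ in turn.

In (ii), averaging $\rho([au,bv])$ over $u$ gives $\chi(1)^{-1}\mathrm{tr}(\rho(bv)^{-1})\rho(bv)$, and the average of this over $v$ is $\chi(1)^{-2}I$. Now use independence.

In (iii), $\nu$ is a continuous homomorphism $N^{(2c)}\to N$. By (i), no non-trivial character of $N$ is trivial on its image.
\end{proof}

\medskip
For finite $N$, put $f(y)=|N|\,\mathbb{P}(\nu=y)$. Fourier inversion reads
\begin{equation}
f(y)=\sum_{\chi\in\mathrm{Irr}(N)}\chi(1)\,\mathrm{tr}\left(\mathbb{E}\rho_\chi(\nu)\cdot\rho_\chi(y)^{-1}\right). \label{inv}
\end{equation}
Let $\mathcal{I}$ be the set of non-trivial $\langle\mathbf{x}\rangle$-invariant irreducible characters of $N$. From (i), (\ref{inv}) and Plancherel's formula we get
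\begin{align}
|f(y)-1|&\leq\sum_{\chi\in\mathcal{I}}\chi(1)^{2-2c}, \label{sup}\\
\frac1{|N|}\sum_{y\in N}|f(y)-1|^2&=\sum_{\chi\in\mathcal{I}}\chi(1)^{2-4c}. \label{L2}
\end{align}

When $N$ is one of the soluble `quasi-minimal' normal subgroups of \cite{NS1}, of the special kind we shall meet, the invariant characters are easily described.

\begin{lemma}
\label{sol}Let $N=[N,G]$ be a finite normal subgroup of a group $G$ with $G=\mathrm{C}_G(N)\langle g_1,\ldots,g_d\rangle$. Put $Z=N\cap\mathrm{Z}(G)$, and suppose that $V=N/Z$ is an abelian chief factor of $G$. Then
\[
|N/N'|\leq|V|^d\qquad\text{and}\qquad|N'|\leq|V|.
\]
The group $N$ has at most $|V|^{d-1}(|N'|-1)$ non-trivial $G$-invariant irreducible characters, and each of them has degree $|V|^{1/2}$.
\end{lemma}

\begin{proof}
Put $M=N/N'$. Then $M=[M,G]=\prod_i[M,g_i]$. Each $[M,g_i]$ is a homomorphic image of $V$, so $|M|\leq|V|^d$ and $|Z/N'|\leq|V|^{d-1}$.

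Fix $v\in N\smallsetminus Z$. The map $x\mapsto[v,x]$ induces a homomorphism $V\to N'$. Its image is central in $G$, so equals $[v^g,N]$ for every $g\in G$. As the $v^g$ generate $N$ modulo $Z$, the image is $N'$. Thus $|N'|\leq|V|$.

Let $\chi\neq1$ be irreducible and $G$-invariant. It is not linear, because $N=[N,G]$. So $\chi|_Z=\chi(1)\lambda$, where the linear character $\lambda$ is non-trivial on $N'$. The form $\lambda([x,y])$ on $V$ is $G$-invariant and non-trivial, hence non-degenerate. Therefore $\chi$ vanishes outside $Z$, has degree $|V|^{1/2}$, and is determined by $\lambda$. There are $|Z/N'|(|N'|-1)$ possibilities for $\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Put $c=d+1$, and argue by induction on $|K|$. If $K=1$, take $a_i=1$ and $b_i=g_i$. Suppose that $K\neq1$. For any $N\vartriangleleft G$ with $1\neq N\leq K$, the inductive hypothesis for $G/N$, $H/N$ and $CN/N$ provides a tuple $\mathbf{x}$ with
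\begin{equation}
a_i\in H,\qquad b_i\in g_iK,\qquad w(\mathbf{x})\in kN,\qquad G=CN\langle\mathbf{x}\rangle. \label{ind}
\end{equation}
Put $Y=H\cap\mathrm{Z}_2(G)$.

\medskip
\emph{The case} $[Y,G]\neq1$.
\medskip

Take $N=[Y,G]$, a central subgroup of $G$. Commutation is a bimultiplicative map $Y\times G\to N$, trivial on $Y\times CG'$, and $G=CG'\langle b_1,\ldots,b_c\rangle$. So $w(\mathbf{x})^{-1}k=\prod_i[y_i,b_i]$ for some $y_i\in Y$. Let $\mathbf{y}$ be obtained from $\mathbf{x}$ by replacing each $a_i$ with $a_iy_i$. Since $[a_iy_i,b_i]=[a_i,b_i][y_i,b_i]$, we have $w(\mathbf{y})=k$.

The subgroup $L=C\langle\mathbf{y}\rangle$ satisfies $G=LY=LG'$. The first equality gives $G'\leq L'N$, and then the second gives $G=LN$. As $N$ is central it follows that $G'=L'$, whence $G=L$, as required.

\medskip
\emph{The case} $[Y,G]=1$.
\medskip

Now $K$ is not central in $G$, since otherwise $H=Y$ and $K=1$. Let $N$ be minimal among the non-central normal subgroups of $G$ contained in $K$, and put $Z=N\cap\mathrm{Z}(G)$. Then $V=N/Z$ is a chief factor of $G$. Also $N=[N,G]$: if not, $[N,G]$ would be central, so that $N\leq Y$ and $[N,G]=1$.

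Choose $\mathbf{x}$ as in (\ref{ind}). Call an $N$-lift $\mathbf{y}$ of $\mathbf{x}$ \emph{bad} if $C\langle\mathbf{y}\rangle\neq G$. We have to find a lift with $w(\mathbf{y})=k$ that is not bad.

Put $G^*=G/CZ$, and let $L^*$ be the image of $\langle\mathbf{y}\rangle$ in $G^*$. Since $Z\leq\mathrm{Z}(G)\cap G'$, no proper subgroup of $G$ supplements $Z$. So $\mathbf{y}$ is bad if and only if $L^*\neq G^*$. If $N\leq CZ$ there are no bad lifts. Otherwise we may identify $V$ with a minimal normal subgroup of $G^*$, and $G^*=VL^*$. A complement to $V$ in $G^*$ contains exactly one element from each coset $g_iV$ ($1\leq i\leq d$), and is generated by these elements. As the $g_i$ themselves generate $G^*$, there are fewer than $|V|^d$ complements. Hence for a random lift,
\begin{equation}
\mathbb{P}(L^*\text{ is a complement to }V)<|V|^{d-2c}=|V|^{-d-2}. \label{compl}
\end{equation}

Suppose that $V$ is abelian. If $\mathbf{y}$ is bad then $L^*$ is a complement to $V$, so the probability of this is less than $|V|^{-d-2}$. On the other hand, every $\langle\mathbf{x}\rangle$-invariant character of $N$ is $G$-invariant, by (\ref{ind}). So (\ref{sup}) and Lemma \ref{sol} give
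\[
\mathbb{P}(w(\mathbf{y})=k)\geq\frac{1-|V|^{d-1}(|V|-1)|V|^{-d}}{|N|}=\frac1{|V||N|}\geq|V|^{-d-2}.
\]
The required lift therefore exists.

\subsection{Non-abelian chief factors}\label{nonab}

It remains to treat the case where $V=S_1\times\cdots\times S_n$, with each $S_i$ isomorphic to a simple group $S$. Now $N=N'Z$, so $N=[N,G]\leq N'$ and $N$ is perfect. Also $N\nleq CZ$, so $G^*$ is non-abelian, $d\geq2$ and $c\geq3$. Let $T$ be the universal covering group of $S$. We use two standard consequences of the classification: $S$ is $2$-generated, so $|\mathrm{Aut}(S)|\leq|S|^2$; and $|T|\leq|S|^{3/2}$, by the list of Schur multipliers in \cite{ATLAS}.

Call a lift $\mathbf{y}$ \emph{large} if the normalizer of $S_1$ in $\langle\mathbf{y}\rangle$ induces on $S_1$ a group containing $\mathrm{Inn}(S_1)$.

\begin{proposition}
\label{large}With probability at least $\frac1{12}|S|^{-3n/2}$, a random $N$-lift $\mathbf{y}$ of $\mathbf{x}$ is large and $w(\mathbf{y})$ is conjugate to $k$ under $N$.
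\end{proposition}

Granting this, we finish the proof of Proposition \ref{key}. Suppose that $\mathbf{y}$ is both large and bad, and put $D=L^*\cap V$. The projection of $D$ to $S_1$ is normal in $S_1$, and $L^*$ permutes the $S_i$ transitively. So either $D=1$, a case covered by (\ref{compl}), or $n\geq2$ and $D$ is a proper subdirect product of the $S_i$.

In the second case $D$ is a direct product of full diagonal subgroups, one for each block of a $G$-invariant partition of $\{S_1,\ldots,S_n\}$. The blocks have a common size $m\geq2$, and $|V:D|=|S|^{n-n/m}\geq|S|^{n/2}$. The partition is determined by the block containing $S_1$, so there are at most $2^{n-1}$ possibilities for it. Each partition gives $|\mathrm{Aut}(S)|^{n-n/m}\leq|V:D|^2$ subgroups $D$. Since $\mathrm{N}_V(D)=D$, the probability that $L^*$ normalizes a given $D$ is at most $|V:D|^{-2c}\leq|V:D|^{-6}$. Altogether
\[
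\mathbb{P}(\mathbf{y}\text{ is large and bad})\leq|S|^{-4n}+2^{n-1}|S|^{-2n},
\]
where the second term is absent if $n=1$.

As $|S|\geq60$, the product of this bound with $|S|^{3n/2}$ is at most $60^{-5/2}$ if $n=1$, and at most $60^{-5}+1/30$ if $n\geq2$. Both numbers are less than $1/12$. So there is a lift $\mathbf{y}$, not bad, with $w(\mathbf{y})$ conjugate to $k$ under $N$. A suitable $N$-conjugate of $\mathbf{y}$ is the lift we require.

\medskip
Proposition \ref{large} depends on the following lemma, proved in Subsection \ref{lemmas}.

\begin{lemma}
\label{three}Suppose that $T$ is a normal subgroup of a group $\Gamma$. Let $\mathbf{x}\in\Gamma^{(6)}$ and $k\in w(\mathbf{x})T$. With probability at least $1/(12|T|)$, a random $T$-lift $\mathbf{y}=(y_1,\ldots,y_6)$ of $\mathbf{x}$ has both of the following properties: $w(\mathbf{y})=k$, and $\langle y_1,y_2\rangle$ induces on $S$ a group containing $\mathrm{Inn}(S)$.
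\end{lemma}

\noindent\textbf{Proof of Proposition \ref{large}.} As in \cite{NS1}, we reduce an equation in $N$ to an equation in a single quasisimple factor. A covering surface will do the bookkeeping.

Let $\widetilde N=T_1\times\cdots\times T_n$ be the universal covering group of $V$, where $T_i\cong T$ covers $S_i$. It admits an action of $G$ and a $G$-equivariant epimorphism onto $N$. Let $\Pi$ be the free group on a $2c$-tuple $\boldsymbol\xi$, and put $\omega=w(\boldsymbol\xi)$. Mapping $\boldsymbol\xi$ to $\mathbf{x}$ defines an action of $\Pi$ on $\widetilde N$ and a homomorphism $\widetilde N\rtimes\Pi\to G$. Choose $\kappa\in\widetilde N$ so that $\omega\kappa$ maps to $k$. A random $\mathbf{u}\in\widetilde N^{(2c)}$ defines a section $\sigma:\Pi\to\widetilde N\rtimes\Pi$ by $\sigma(\boldsymbol\xi)=\boldsymbol\xi\cdot\mathbf{u}$, and the image $\mathbf{y}$ of $\sigma(\boldsymbol\xi)$ in $G^{(2c)}$ is a random $N$-lift of $\mathbf{x}$.

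The group $\Pi$ permutes the $T_i$ transitively. Let $\Pi_1$ be the stabilizer of $T_1$, let $p:\widetilde N\rtimes\Pi_1\to T_1\rtimes\Pi_1$ be the projection, and put $\sigma_1=p\circ\sigma|_{\Pi_1}$.

We claim that $\sigma_1$ is uniformly distributed among the sections $\Pi_1\to T_1\rtimes\Pi_1$. The $2cn$ coordinates of $\mathbf{u}$ correspond to the edges of the Schreier graph of $\Pi_1$. For $\gamma\in\Pi_1$, the element $\gamma^{-1}\sigma_1(\gamma)$ is a product of $\Pi$-conjugates of these coordinates or their inverses, with one factor for each edge of the loop $\gamma$. Fix the coordinates on a spanning tree. Each Schreier generator of $\Pi_1$ then involves just one of the remaining coordinates, just once, and distinct generators involve distinct coordinates. The claim follows.

Regard $\Pi$ as the fundamental group of a compact orientable surface of genus $c$ with a single boundary curve $\omega$. Suppose that $\omega$ has $s$ cycles on $\{T_1,\ldots,T_n\}$, of lengths $m_1,\ldots,m_s$. The $n$-sheeted cover corresponding to $\Pi_1$ has $s$ boundary curves, and its genus $h$ satisfies $2-2h-s=n(1-2c)$. As $s\leq n$, we have $h\geq1+n(c-1)\geq3$. The standard presentation of its fundamental group is
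\[
\Pi_1=\Big\langle\alpha_1,\beta_1,\ldots,\alpha_h,\beta_h,z_1,\ldots,z_s\ \Big|\ \prod_{i=1}^h[\alpha_i,\beta_i]=z_1\cdots z_s\Big\rangle.
\]
Here $z_j=t_j\omega^{m_j}t_j^{-1}$, for some $t_j\in\Pi$ such that $T_1^{t_j}$ belongs to the $j$th cycle.

Put $z_j^*=p(t_j(\omega\kappa)^{m_j}t_j^{-1})\in z_jT_1$. Let $\mathcal{E}$ be the event that $\sigma_1(z_j)=z_j^*$ for every $j$, and that $\langle\sigma_1(\alpha_1),\sigma_1(\beta_1)\rangle$ induces on $S_1$ a group containing $\mathrm{Inn}(S_1)$. The $\alpha_i,\beta_i$ and $z_1,\ldots,z_{s-1}$ form a free basis of $\Pi_1$. So the conditions on $z_1,\ldots,z_{s-1}$ hold with probability $|T|^{1-s}$. Assume that they hold, and fix $\sigma_1(\alpha_i)$ and $\sigma_1(\beta_i)$ for $i>3$. The condition on $z_s$ then prescribes the value of $\prod_{i\leq3}[\sigma_1(\alpha_i),\sigma_1(\beta_i)]$ within its coset of $T_1$. By Lemma \ref{three},
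\[
\mathbb{P}(\mathcal{E})\geq\tfrac1{12}|T|^{-s}\geq\tfrac1{12}|S|^{-3n/2}.
\]

Suppose that $\mathcal{E}$ occurs. Then $\mathbf{y}$ is large, and it will suffice to show that $\sigma(\omega)$ and $\omega\kappa$ are conjugate under $\widetilde N$. Put $T_{(j)}=T_1^{t_j}$. Since $\sigma(t_j)\in\widetilde Nt_j$, the equation $\sigma_1(z_j)=z_j^*$ implies that $\sigma(\omega)^{m_j}$ and $(\omega\kappa)^{m_j}$ have $T_{(j)}$-conjugate images in $T_{(j)}\rtimes\langle\omega^{m_j}\rangle$. This is the usual criterion for conjugacy in a wreath product. To spell it out, each element of $\omega\widetilde N$ is $\widetilde N$-conjugate to one of the form $\omega\tau_1\cdots\tau_s$ with $\tau_j\in T_{(j)}$, and the image of its $m_j$th power is then $\omega^{m_j}\tau_j$. For $y\in T_{(j)}$, conjugation by $yy^{\omega}\cdots y^{\omega^{m_j-1}}$ preserves this form, conjugates $\omega^{m_j}\tau_j$ by $y$, and leaves the other $\tau_i$ unchanged. The proposition follows.

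\subsection{Some lemmas}\label{lemmas}

Let $T$ again be the universal covering group of a finite simple group $S$, and put $\zeta(t)=\sum_{\chi\in\mathrm{Irr}(T)}\chi(1)^{-t}$. Strong asymptotic results on this function are due to Liebeck and Shalev \cite{LiSh}. We need a crude estimate valid for every $S$.

\begin{lemma}
\label{zeta}$\zeta(2)(\zeta(6)-1)\leq1/4$.
\end{lemma}

\begin{proof}
Let $m$ be the least degree of a non-trivial irreducible character of $T$, and put $\alpha=\zeta(2)-1$. Since $\zeta(6)-1\leq\alpha m^{-4}$, it suffices to show that
\begin{equation}
\alpha\leq(m^2-1)/2. \label{alpha}
\end{equation}
Writing $\mathrm{k}(T)$ for the number of conjugacy classes, we see that (\ref{alpha}) follows from
\begin{equation}
\mathrm{k}(T)\leq m^2(m^2-1)/2. \label{classes}
\end{equation}
The data on individual groups below are from \cite{ATLAS}.

\medskip
\emph{Case (a):} $m\leq4$. By \cite{B}, $S$ is one of $\mathrm{Alt}(5)$, $\mathrm{PSL}_2(7)$, $\mathrm{Alt}(6)$, $\mathrm{Alt}(7)$, $\mathrm{PSp}_4(3)$. In the first case the non-trivial degrees are $2,2,3,3,4,4,5,6$, so $\alpha<1$ and (\ref{alpha}) holds. In the others $(\mathrm{k}(T),m)$ is respectively $(11,3)$, $(31,3)$, $(40,4)$, $(34,4)$, and (\ref{classes}) holds. From now on assume that $m\geq5$.

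\medskip
\emph{Case (b):} $S=\mathrm{Alt}(n)$ with $n\geq8$. Here $m\geq7$, so we need $\alpha\leq24$. For a partition $\lambda$ let $f^\lambda$ be the degree of the corresponding character of the symmetric group, and put $j(\lambda)=|\lambda|-\max\{\lambda_1,\lambda_1'\}$. Then $f^\lambda\geq2^{j(\lambda)/2}$ (cf.\ \cite{GLT}). This follows by induction from the branching rule: removing a box lowers $j$ by at most $1$, and unless $\lambda$ is a single row or column there are at least two removable boxes, either at once or after one removal.

Each non-trivial irreducible character of $\mathrm{Alt}(n)$ is one of at most two constituents, of equal degree, arising from some $\lambda$ with $n>\lambda_1\geq\lambda_1'$. With $p(j)$ the partition function, these characters contribute to $\alpha$ at most
\[
8\sum_{j\geq1}p(j)2^{-j}=8\Big(\prod_{i\geq1}(1-2^{-i})^{-1}-1\Big)<20.
\]
The faithful irreducible characters of $T$ have degree at least $2^{(n-3)/2}$, and there are at most two for each partition of $n$ into distinct parts (see \cite{HH}, \cite{KT}). Such a partition is determined by its parts of size at most $n/2$. So these characters contribute at most $2^{1+n/2}\cdot2^{3-n}\leq1$.

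\medskip
\emph{Case (c):} $S$ is of Lie type with non-exceptional multiplier, and is not the Tits group. Then $T$ is the group of fixed points of a Steinberg endomorphism on a simply connected simple algebraic group. Let $r$ be the rank of the latter and $q$ the field parameter (with $q^2$ an odd power of $2$ or $3$ for Suzuki and Ree groups). We have $\mathrm{k}(T)\leq27.2q^r$ by \cite{FG}, Theorem 1.1, and $m\geq(q^r-1)/2$ by the bounds of \cite{LaS}. So $\mathrm{k}(T)\leq27.2(2m+1)$, which implies (\ref{classes}) since $m\geq5$.

\medskip
\emph{Case (d):} $S$ is sporadic, the Tits group, or one of
\begin{gather*}
\mathrm{PSL}_3(4),\ \mathrm{PSU}_4(3),\ \mathrm{PSU}_6(2),\ \mathrm{Sp}_6(2),\ \Omega_7(3),\ \Omega_8^+(2),\\
G_2(3),\ G_2(4),\ F_4(2),\ {}^2\!E_6(2),\ {}^2\!B_2(8).
\end{gather*}
Here $m\geq6$, so the right-hand side of (\ref{classes}) is at least $630$. At most $\mathrm{k}(S)$ irreducible characters of $T$ lie over each character of $\mathrm{Z}(T)$, so $\mathrm{k}(T)\leq|\mathrm{Z}(T)|\mathrm{k}(S)$. This product is at most $552$, with two exceptions. For ${}^2\!E_6(2)$ it is $12\cdot126$, while $m=1938$, so (\ref{classes}) holds. For $\mathrm{PSU}_4(3)$ we have $\mathrm{Z}(T)\cong C_3^2\times C_4$, $\mathrm{k}(S)=20$ and $m=6$. Half of the characters of $\mathrm{Z}(T)$ have order divisible by $4$. Taking determinants, we see that the characters lying over these have degree divisible by $4$, hence at least $8$. Thus $\alpha\leq360/36+360/64<16$, and (\ref{alpha}) holds.
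\end{proof}

\medskip
\noindent\textbf{Proof of Lemma \ref{three}.} Let $\mathcal{G}$ be the event that $\langle y_1,y_2\rangle$ induces a group containing $\mathrm{Inn}(S)$. If $A$ is an almost simple group with socle $S$ and $A/S$ is $2$-generated, then $A$ is $2$-generated \cite{DL}, and at least $53/90$ of the pairs generating $A$ modulo $S$ generate $A$ \cite{MQR}. By Gasch\"utz's lemma \cite{Ga2}, this proportion is the same within each pair of cosets generating $A/S$. Hence $\mathbb{P}(\mathcal{G})\geq53/90$.

Let $f_1$ and $f_2$ be the densities of the independent variables $X=[y_1,y_2]$ and $[y_3,y_4][y_5,y_6]$, relative to the uniform distributions on their cosets of $T$. By (\ref{L2}), the normalized $L^2$-norms satisfy
\[
\|f_1\|^2\leq\zeta(2),\qquad\|f_2-1\|^2\leq\zeta(6)-1
\]
(this way of estimating the distribution of a commutator is from \cite{GS}). The Cauchy--Schwarz inequality and Lemma \ref{zeta} now give
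\begin{align*}
|T|\cdot\mathbb{P}(\mathcal{G}\text{ and }w(\mathbf{y})=k)&=\mathbb{E}\left(1_{\mathcal{G}}\,f_2(X^{-1}k)\right)\\
&\geq\mathbb{P}(\mathcal{G})-\mathbb{E}\left|f_2(X^{-1}k)-1\right|\\
&\geq\frac{53}{90}-\|f_1\|\,\|f_2-1\|\geq\frac{53}{90}-\frac12>\frac1{12}.
\end{align*}

\medskip
\noindent\textbf{Proof of Lemma \ref{goto}.} For $a=b=1$ this is Got\^o's theorem \cite{Go}. We adapt its proof, using a variant of Springer's twisted Coxeter elements \cite{Sp}.

Fix a maximal torus $U$ of $P$ and a base $\Delta$ of the root system, and let $B$ be the stabilizer in $G$ of the pair $(U,\Delta)$. Then $G=BP$ and $B\cap P=U$. Every automorphism of $P$ preserves some such pair \cite{dS}, so every element of $G$ is $P$-conjugate to an element of $B$. The set $\{[au,bv]\mid u,v\in P\}$ is invariant under conjugation by $P$, and depends only on $aP$ and $bP$. So we may assume that $a,b\in B$, and need only show that this set contains $[a,b]U$.

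Choose one $\langle b\rangle$-orbit $J$ inside each $\langle a,b\rangle$-orbit on $\Delta$. Let $w_J$ be the longest element of the parabolic subgroup of the Weyl group corresponding to $J$, and let $\delta_J$ be the sum of the roots in $J$. In its action on the real span of $\Delta$, the element $w_J$ commutes with $b$, and induces on the fixed space of $b$ the reflection in $\delta_J$. Let $s\in\mathrm{N}_P(U)$ represent the product of the $w_J$, in any order. Then $[s,b]\in U$, so $[sa,b]\in[a,b]U$.

Suppose that a vector $\eta$ is fixed by both $sa$ and $b$. Then $\eta^s-\eta$ is a linear combination of the $\delta_J$. It is also equal to $\eta^{a^{-1}}-\eta$, whose coefficients sum to zero over each $\langle a,b\rangle$-orbit on $\Delta$. Hence $\eta^s=\eta=\eta^a$. A product of reflections in linearly independent vectors fixes only what is orthogonal to all of them, so $\eta$ is orthogonal to every $\delta_J$. Being $\langle a,b\rangle$-invariant, $\eta$ is orthogonal to $\Delta$, and so $\eta=0$.

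Thus $U$ has no non-trivial $\langle sa,b\rangle$-invariant character. By Lemma \ref{fourier}(iii), applied in $\mathrm{N}_G(U)$, the commutators $[sau,bv]$ with $u,v\in U$ fill the coset $[sa,b]U=[a,b]U$. This completes the proof of Theorem \ref{upper}.

\section{The lower bound}

\subsection{The main result}

Fix $d\geq2$. In the next subsection we show that Proposition \ref{key} fails with one commutator fewer:

\begin{proposition}
\label{obstr}There exist a finite $d$-generator group $B$ and an element $z\in B'$ such that no $\mathbf{x}\in B^{(2d)}$ satisfies both $w(\mathbf{x})=z$ and $\langle\mathbf{x}\rangle=B$.
\end{proposition}

\noindent\textbf{Proof of Theorem \ref{lower}.} Choose a prime $\ell$ not dividing $|B|$, let $W=\mathbb{F}_\ell B$ be the right regular module, and put $G=W\rtimes B$. Write $B=F/R$ with $F$ free of rank $d$. By \cite{Ga1}, $R/R'R^\ell\cong\mathbb{F}_\ell\oplus W^{(d-1)}$ as a $B$-module. So $F$ maps onto an extension of $W$ by $B$, which splits by the Schur--Zassenhaus theorem. Thus $G$ is a $d$-generator group.

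For $L\leq B$ put $e_L=|L|^{-1}\sum_{g\in L}g\in W$. The element $v=1-e_B$ lies in $[W,B]$, so $vz\in G'$ (the product being taken in $G$). Suppose that $vz=w(\mathbf{y})$ with $\mathbf{y}\in G^{(2d)}$. Let $\mathbf{x}$ be the image of $\mathbf{y}$ in $B^{(2d)}$ and put $L=\langle\mathbf{x}\rangle$. Then $w(\mathbf{x})=z$. Since $WL/[W,L]$ is the direct product of $L$ and the abelian group $W/[W,L]$, we also have $v\in[W,L]$. In the group algebra this gives $0=ve_L=e_L-e_B$. So $L=B$, contradicting Proposition \ref{obstr}.

\subsection{The construction}

The idea is to make the number of invariant characters in Lemma \ref{sol} as large as possible, so that the terms of (\ref{inv}) cancel exactly. We start from a non-split extension found by Griess \cite{Gr}; related extensions underlie the parity results of Sawin and Wood on $3$-manifold groups \cite{SW}.

Let $E$ be the extraspecial group $2_+^{1+8}$. Put $A_0=\mathrm{Aut}(E)$, $V=\mathrm{Inn}(E)\cong\mathbb{F}_2^8$ and $Q=A_0/V$. Then $Q$ is the full orthogonal group $\mathrm{O}_8^+(2)$, which is $2$-generated (cf.\ \cite{DL}) and acts absolutely irreducibly on $V$. According to \cite{Gr}, \emph{$A_0$ does not split over $V$}.

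The unique faithful irreducible representation of $E$, of degree $16$, gives rise to an embedding $\overline\rho:A_0\to\mathrm{PGL}_{16}(\mathbb{C})$. The subgroup $\overline\rho(V)$ is its own centralizer in $\mathrm{PGL}_{16}(\mathbb{C})$. Indeed, a matrix centralizing it projectively induces on $E$ an automorphism that is trivial on $E/\mathrm{Z}(E)$, hence inner, and Schur's lemma applies.

\medskip
\emph{Step 1: the group} $A$.
\medskip

Fix an epimorphism $F\to Q$, where $F$ is free of rank $d$. It has $s=|V|^d$ lifts to homomorphisms $F\to A_0$. Let $A\leq A_0^{(s)}$ be the image of $F$ under their product, and let $\pi_1,\ldots,\pi_s:A\to A_0$ be the coordinate projections. These are distinct homomorphisms.

We claim that $A$ contains the diagonal subgroup $\Delta$ of $V^{(s)}$. Suppose not. The $Q$-module $V^{(s)}$ is semisimple, and its submodule $A\cap V^{(s)}$ meets the simple submodule $\Delta$ trivially. So there is a $Q$-homomorphism $\theta:V^{(s)}\to V$ that kills $A\cap V^{(s)}$ and sends $(v,\ldots,v)$ to $v$. The rule
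\[
y\cdot(g,\ldots,g)\longmapsto\theta(y)g\qquad(y\in V^{(s)},\ g\in A_0)
\]
is then a well-defined homomorphism to $A_0$ from a group containing $A$. It induces a map $Q=A/(A\cap V^{(s)})\to A_0$ that splits $A_0$ over $V$, a contradiction.

\medskip
\emph{Step 2: the group} $B$.
\medskip

Let $B$ be a Schur covering group of $A$. The kernel $D$ of $B\to A$ lies in $\mathrm{Z}(B)\cap B'$, so $B$ is a $d$-generator group. Each projective representation $\overline\rho\circ\pi_j$ lifts to a linear representation $\rho_j$ of $B$.

Let $\widetilde\Delta$ be the inverse image of $\Delta$ in $B$, and put $N=[\widetilde\Delta,B]$. Then $ND=\widetilde\Delta$, so $N=[N,B]$ and $N/(N\cap\mathrm{Z}(B))\cong V$. Thus Lemma \ref{sol} applies to $N$. Each $\rho_j|_N$ has projective image $\overline\rho(V)$, so it is irreducible; in particular $N'\neq1$. The map $\lambda\mapsto\lambda([x,y])$ embeds the character group of $N'$ in the space of $Q$-invariant bilinear forms on $V$, which has order $2$ by absolute irreducibility. So $N'=\langle z\rangle$ has order $2$, and $\rho_j(z)=-I$ for every $j$.

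Suppose that $t^{-1}\rho_i(x)t=\rho_j(x)$ for all $x\in N$. By Schur's lemma, $t^{-1}\rho_i(g)t$ and $\rho_j(g)$ then differ by a scalar for every $g\in B$. As $\pi_i$ and $\pi_j$ agree on $\Delta$, the image of $t$ in $\mathrm{PGL}_{16}(\mathbb{C})$ centralizes $\overline\rho(V)$, and so belongs to it. Therefore $\pi_j$ is conjugate to $\pi_i$ by an element of $V$.

It follows that the $\rho_j|_N$ afford at least $s/|V|=|V|^{d-1}$ distinct characters. By Lemma \ref{sol} they afford exactly this many, and these are all the non-trivial $B$-invariant irreducible characters of $N$.

\medskip
\emph{Step 3: proof of Proposition \ref{obstr}.}
\medskip

Suppose that $\mathbf{x}\in B^{(2d)}$ generates $B$ and that $w(\mathbf{x})=z$. Let $\mathbf{y}$ be a random $N$-lift of $\mathbf{x}$, and put $\nu=z^{-1}w(\mathbf{y})$. Lemma \ref{fourier}(ii) gives $\mathbb{E}\rho_j(\nu)=-16^{-2d}I$ for each $j$. By Lemma \ref{fourier}(i), the characters that are not $B$-invariant contribute nothing to (\ref{inv}). Since $|V|=16^2$, we obtain
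\[
|N|\cdot\mathbb{P}(\nu=1)=1-|V|^{d-1}\cdot16^{2-2d}=0.
\]
But $\nu=1$ when $\mathbf{y}=\mathbf{x}$. This contradiction proves the proposition, and with it Theorem \ref{lower}.

\end{document}
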